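\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\car}{\mathscr{S}}
\newcommand{\cone}{\mathscr{C}}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dive}{div}

\title[A Markov superposition principle]{A Markov superposition principle for the inhomogeneous continuity equation, and Kellerer's theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

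\begin{document}

\begin{abstract}
We consider positive measure solutions of $\partial_t\rho_t+\dive(v\rho_t)=g\rho_t$ with finite Hellinger--Kantorovich energy. We prove that each of them is a Markov superposition of characteristics: at every time, the past and the future of a particle are independent given its position. Neither regularity of the coefficients nor uniqueness of characteristics is assumed. The proof rests on a selection theorem, by which a compact set of path laws with prescribed one-time marginals contains a Markov law as soon as it is stable under concatenation. We give two further applications. First, the superposition principle for Fokker--Planck equations and Lisini's lifting theorem hold with Markov processes. Second, every family of probability measures on $\R^d$ that increases in convex order is the family of marginals of a Markov martingale. For $d=1$ this is Kellerer's theorem of 1972.
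\end{abstract}

\maketitle

\section{Introduction}

This paper asks whether a solution of a continuity equation can be realized by particles without memory. Let $\Om\subset\R^d$ be the closure of a bounded domain. Let $t\mapsto\rho_t\in\M^+(\Om)$, $t\in[0,1]$, be a narrowly continuous distributional solution of
\begin{equation}\label{eq:CE}
\partial_t\rho_t+\dive(v\rho_t)=g\rho_t\quad\text{in }(0,1)\times\Om
\end{equation}
with no flux through $\partial\Om$, where $v$ and $g$ are Borel and
\begin{equation}\label{eq:energy}
\int_0^1\!\int_\Om |v|^2+|g|^2\,d\rho_t\,dt<\infty .
\end{equation}
Bredies, Carioni and Fanzon \cite{BCF} proved that there is a finite measure $\sigma$ on the space $\car_\Om$ of narrowly continuous curves $\omega_t=h(t)\delta_{\gamma(t)}$ such that
\begin{equation}\label{eq:rep}
\int_\Om\phi\,d\rho_t=\int_{\car_\Om}h(t)\phi(\gamma(t))\,d\sigma(\omega)\qquad\text{for all }\phi\in C(\Om),\ t\in[0,1],
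\end{equation}
and such that $\sigma$-almost every curve is a characteristic:
\begin{equation}\label{eq:ODE}
\dot\gamma(t)=v(t,\gamma(t))\ \text{ a.e. in }\{h>0\},\qquad \dot h(t)=g(t,\gamma(t))h(t)\ \text{ a.e. in }(0,1).
\end{equation}
This extends the superposition principles of Ambrosio \cite{A,AGS} for $g=0$ and of Maniglia \cite{Ma} for bounded $g$. Almi and Sodini \cite{AS} have since treated the whole space.

The coefficients depend only on time and position, but $\sigma$ need not share this feature. Where characteristics meet and separate, the branch that a particle takes may depend on its whole history. The transition kernels of $\sigma$ then need not compose, and they cannot serve as a substitute for a flow. We prove that memory can always be removed without changing $\rho_t$. The same holds for diffusions, for optimal lifts of curves in Wasserstein spaces, and for martingales with given marginals.

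We recall what was known. The Markov property follows from suitable uniqueness or extremality hypotheses on the equation; see Rehmeier and R\"ockner \cite{RR}. Without uniqueness, the standard tool is Krylov's selection theorem \cite{Kr}. It works by optimizing the one-time marginals, so it does not allow one to prescribe them. On the real line, Boubel and Juillet \cite{BJ1,BJ2} used the order structure to construct a Markov lift of minimal action of any absolutely continuous curve in the Wasserstein space, and left higher dimensions open. Pitcho \cite{P2} obtained a unique Markov selection for divergence-free fields that are singular on a countable set of times. Other constructions of Markov measures on continuous paths are in \cite{BMN,P1}. Work on martingales is discussed in Section \ref{sec:intro-kel}.

The obstacle is the same in all these problems. A representation can be made Markov at one time $c$ by \emph{concatenation}: one draws the position at time $c$, and then draws the past and the future independently. This can be repeated at finitely many times, and the resulting measures have limit points. However, the Markov property is not closed under weak convergence, even with fixed marginals. For instance, let $U$ be uniform on $[0,1]$, with $n$-th binary digit $U_n$. Then $(U_n,U,U_n)$ is Markov. It converges in law to $(\xi,U,\xi)$ with $\xi$ independent of $U$, which is not Markov. The one-dimensional results \cite{Ke,BJ1} avoid this by using classes of Lipschitz or monotone kernels, on which concatenation is jointly continuous. Our argument needs only continuity in each factor separately, which always holds.

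We state the results in the rest of this introduction. Section \ref{sec:prelim} fixes notation. Section \ref{sec:functional} contains the core of the argument, a selection theorem for families of contractions between Hilbert spaces. The Markov superposition principle is proved in Section \ref{sec:main}, and the two applications in Sections \ref{sec:FP} and \ref{sec:kellerer}.

\subsection{Main result}

Formula \eqref{eq:rep} is unchanged if a curve is multiplied by a constant and its $\sigma$-weight is divided by that constant. The value $h(t)$ is therefore arbitrary, and could even be used to store the history of the particle. A meaningful Markov property must condition on the position alone.

For $\sigma$ satisfying \eqref{eq:rep}, let $\sigma_t$ be the image of $h(t)\sigma$ under $\omega\mapsto\omega/h(t)$. Under $\sigma_t$ the point $\gamma(t)$ has distribution $\rho_t$. We denote the corresponding conditional probabilities by $\sigma_{t,x}$, so that $\sigma_t=\int_\Om\sigma_{t,x}\,d\rho_t(x)$. We call $\sigma$ a \emph{Markov representation} if, for every $t\in[0,1]$ and $\rho_t$-a.e.\ $x$, the restrictions $\omega|_{[0,t]}$ and $\omega|_{[t,1]}$ are independent under $\sigma_{t,x}$. When $g=0$ this is the usual Markov property of $\gamma$.

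\begin{theorem}\label{thm:main}
Let $t\mapsto\rho_t\in\M^+(\Om)$ be a narrowly continuous solution of \eqref{eq:CE}, with Borel coefficients satisfying \eqref{eq:energy}. Then $\rho$ has a Markov representation $\sigma\in\M^+(\car_\Om)$ concentrated on solutions of \eqref{eq:ODE} for which $\{h>0\}$ is an interval.
\end{theorem}

By \cite[Theorem 6.3]{BCF}, the curves that occur are multiples of extremal points of the unit ball of the coercive Hellinger--Kantorovich energy. Theorem \ref{thm:main} is deduced from a general selection principle, Theorem \ref{thm:selection}. For continuous processes it reads as follows.

\begin{theorem}\label{thm:cont}
Let $E$ be a Polish space. Let $\Pp$ be a nonempty, narrowly compact set of probability measures on $C([0,1];E)$, all with the same one-time marginals. Suppose that the concatenation of any two elements of $\Pp$ at any time belongs to $\Pp$. Then $\Pp$ contains the law of a Markov process.
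\end{theorem}

Here and below, \emph{Markov} means that at every deterministic time the past and the future are conditionally independent given the present. This cannot be strengthened to the Markov property for the right-continuous filtration; see Remark \ref{rem:sharp}.

The proof does not try to make a sequence of concatenations converge to a Markov law. We pass to a minimal compact set that is stable under concatenation, an idea taken from Ellis's lemma on idempotents in compact semigroups \cite{El}. We then show that a Baire-generic element of this set satisfies the Chapman--Kolmogorov equations. Baire's theorem handles only countably many conditions, whereas there are uncountably many times. We bridge this gap with a monotonicity property of $L^2$ norms, which controls all times through countably many inequalities.

\subsection{Diffusions and optimal lifts}

Let $v$ and $a$ be Borel maps on $(0,1)\times\R^d$, with values in $\R^d$ and in the nonnegative symmetric matrices respectively. Set $L_t\phi=v_t\cdot\nabla\phi+\frac12a_t:\nabla^2\phi$. A probability measure on $C([0,1];\R^d)$ solves the martingale problem for $L$ if $\phi(X_t)-\int_0^tL_r\phi(X_r)\,dr$ is a martingale for all $\phi\in C_c^\infty(\R^d)$, where $X$ is the canonical process.

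\begin{theorem}\label{thm:FP}
Let $(\mu_t)_{t\in[0,1]}$ be a narrowly continuous curve of probability measures solving $\partial_t\mu_t=L_t^*\mu_t$ in distributions, with $\int_0^1\!\int|v|+|a|\,d\mu_t\,dt<\infty$. Then the martingale problem for $L$ has a Markov solution with marginals $\mu_t$.
\end{theorem}

Without the Markov property this is the theorem of Figalli and Trevisan \cite{Fi,Tr}. The case $a=0$ is a Markov version of Ambrosio's principle on $\R^d$. The theorem also applies to the marginals of any It\^o process with integrable drift and quadratic variation. Hence the ``Markovian projection'' of Gy\"ongy and Brunick--Shreve \cite{Gy,BS} can always be chosen to be a Markov process.

The next result extends the existence of a Markov optimal lift \cite{BJ2} from the real line to all complete separable metric spaces.

\begin{theorem}\label{thm:lisini}
Let $E$ be a complete separable metric space and $1<p<\infty$. Let $(\mu_t)_{t\in[0,1]}$ be an absolutely continuous curve in the $p$-Wasserstein space over $E$, with metric speed $|\dot\mu_t|\in L^p(0,1)$. Then there is a Markov process with absolutely continuous paths and marginals $\mu_t$ such that
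\[
\mathbb E\int_0^1|\dot X_t|^p\,dt=\int_0^1|\dot\mu_t|^p\,dt .
\]
\end{theorem}

\subsection{Markov martingales with given marginals}\label{sec:intro-kel}

For probability measures on $\R^d$ with finite first moments, write $\mu\preceq\nu$ if $\int\phi\,d\mu\le\int\phi\,d\nu$ for all convex $\phi$. Strassen \cite{St} proved that $\mu\preceq\nu$ if and only if there is a martingale $(Y,Z)$ with marginals $\mu,\nu$. Kellerer \cite{Ke} proved that on the real line every increasing family $(\mu_t)$ is the family of marginals of a Markov martingale; see also \cite{Lo,BHS}.

The case $d\ge2$ is a long-standing problem. Hirsch and Roynette \cite{HR} obtained a martingale, without the Markov property. Pammer, Robinson and Schachermayer \cite{PRS} obtained a strongly Markov martingale after a Gaussian regularization of the marginals. We prove the statement for the marginals themselves.

\begin{theorem}\label{thm:kellerer}
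Let $d\ge1$. Let $(\mu_t)_{t\in[0,1]}$ be probability measures on $\R^d$ with finite first moments, such that $\mu_s\preceq\mu_t$ for $s\le t$. Then there is a Markov martingale $(X_t)_{t\in[0,1]}$ such that $X_t$ has law $\mu_t$ for every $t$.
\end{theorem}

No continuity in $t$ is assumed. The theorem is compatible with the non-existence examples in $\R^4$ of \cite{PRS}. Those concern the Markov property for the right-continuous filtration, which fails there at the initial time. For our martingale that stronger property holds at all but countably many times (Remark \ref{rem:sharp}).

\section{Preliminaries}\label{sec:prelim}

\subsection{Laws with given marginals}\label{sec:laws}

Let $E$ be a Polish space and $\mathfrak o\notin E$ an additional point. Functions on $E$ are extended by $f(\mathfrak o)=0$. Let $W$ be a set of paths $[0,1]\to E\cup\{\mathfrak o\}$, with evaluation maps $X_t$. For $I\subset[0,1]$, let $\mathcal F_I$ be the $\sigma$-algebra generated by $X_t$, $t\in I$.

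Fix $\sigma$-finite Borel measures $(\mu_t)_{t\in[0,1]}$ on $E$. A \emph{law} is a measure $\eta$ on $(W,\mathcal F_{[0,1]})$ such that $\eta(X_t\in B)=\mu_t(B)$ for all $t$ and all Borel $B\subset E$. Infinite measures and the point $\mathfrak o$ are needed only to handle the source term in \eqref{eq:CE}.

For bounded measurable $A\colon W\to\R$, define $\eta[A\,|\,X_t]\in L^\infty(\mu_t)$ by
\[
\int_W A\,f(X_t)\,d\eta=\int_E\eta[A\,|\,X_t]\,f\,d\mu_t\qquad\text{for all }f\in L^1(\mu_t).
\]
The law $\eta$ is \emph{Markov} if
\begin{equation}\label{eq:markov}
\eta[AB\,|\,X_t]=\eta[A\,|\,X_t]\;\eta[B\,|\,X_t]
\end{equation}
for every $t$ and all bounded $A$, $B$ that are measurable for $\mathcal F_{[0,t]}$ and $\mathcal F_{[t,1]}$ respectively. A \emph{cylinder function on $I$} is a nonempty finite product $\prod_i f_i(X_{t_i})$ with $t_i\in I$ and with $f_i$ bounded and $\mu_{t_i}$-integrable.

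\begin{definition}\label{def:concat}
A law $\zeta$ is a \emph{concatenation} of the laws $\eta,\eta'$ at time $c$ if
\[
\int A\,d\zeta=\int A\,d\eta,\qquad \int B\,d\zeta=\int B\,d\eta',\qquad
\int AB\,d\zeta=\int_E\eta[A\,|\,X_c]\;\eta'[B\,|\,X_c]\,d\mu_c
\]
for all cylinder functions $A$ on $[0,c]$ and $B$ on $[c,1]$.
\end{definition}

For probability laws on $W=C([0,1];E)$ or $W=E^{[0,1]}$, the concatenation exists and is unique. It is obtained by gluing conditional laws, followed by Kolmogorov's extension theorem in the second case. The three identities then extend to bounded $\mathcal F_{[0,c]}$-measurable $A$ and integrable $\mathcal F_{[c,1]}$-measurable $B$.

\begin{lemma}\label{lem:mart}
In either of these two cases, let $M$ be an adapted process such that $M_t-M_s$ is $\mathcal F_{[s,t]}$-measurable for $s\le t$. If $M$ is a martingale under $\eta$ and $\eta'$, then it is a martingale under their concatenation $\zeta$ at any time $c$.
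\end{lemma}

\begin{proof}
On $[0,c]$ this is clear. Let $c\le s\le t$, and let $A$, $B$ be bounded and measurable for $\mathcal F_{[0,c]}$ and $\mathcal F_{[c,s]}$ respectively. With $\alpha=\eta[A\,|\,X_c]$,
\[
\int AB\,(M_t-M_s)\,d\zeta=\int\alpha(X_c)\,B\,(M_t-M_s)\,d\eta'=0 .
\]
The products $AB$ generate $\mathcal F_{[0,s]}$. The case $s<c<t$ follows from the tower property.
\end{proof}

The \emph{transition operators} of a law are the maps $T^\eta_{s,t}\colon L^2(\mu_t)\to L^2(\mu_s)$, $s\le t$, defined by
\begin{equation}\label{eq:Teta}
\int_E f\;T^\eta_{s,t}\f\,d\mu_s=\int_W f(X_s)\f(X_t)\,d\eta .
\end{equation}
They are contractions by the Cauchy--Schwarz inequality. They and their adjoints are conditional expectations, and so preserve $L^1\cap L^\infty$.

\subsection{Weighted curves}

We follow the notation of \cite{BCF}. The cone $\cone_\Om=\{k\delta_x: k\ge0,\ x\in\Om\}$ carries the flat distance, and $\cone_\Om\setminus\{0\}$ is homeomorphic to $\Om\times(0,\infty)$. The space $\car_\Om=C([0,1];\cone_\Om)$ is Polish. Let $\Ha_\Om\subset\car_\Om$ consist of the curves for which $h$, $\sqrt h$ and $\sqrt h\gamma$ are absolutely continuous with derivatives in $L^2$. Let $\Ha_\Om^{v,g}\subset\Ha_\Om$ consist of those that solve \eqref{eq:ODE}. Define
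\[
\mathscr F(\omega)=\int_{\{h>0\}}h|\dot\gamma|^2+\frac{\dot h^2}{h}+h\,dt\quad\text{on }\Ha_\Om,\qquad \mathscr F=\infty\quad\text{elsewhere}.
\]
We use the following three facts.

\begin{theorem}[{\cite[Lemma 3.8, Proposition 3.10, Theorem 4.3]{BCF}}]\label{thm:BCF}
\leavevmode
\begin{enumerate}
\item[(i)] If $\omega\in\Ha_\Om$ and $\phi\in C^1(\Om)$, then $h\,\phi(\gamma)$ is absolutely continuous, with derivative $\dot h\,\phi(\gamma)+h\nabla\phi(\gamma)\cdot\dot\gamma$.
\item[(ii)] The functional $\mathscr F$ is lower semicontinuous and has compact sublevel sets.
\item[(iii)] Under the hypotheses of Theorem \ref{thm:main}, there is $\sigma\in\M^+(\car_\Om)$ that satisfies \eqref{eq:rep} and is concentrated on $\Ha_\Om^{v,g}\cap\{\|h\|_{L^1}=1\}$.
\end{enumerate}
\end{theorem}

\section{Functional analytic setting}\label{sec:functional}

\subsection{Transition families}

Let $(H_t,\langle\cdot,\cdot\rangle_t)$, $t\in[0,1]$, be real Hilbert spaces. Let $\D$ be a countable set of sections $f=(f_t)$, $f_t\in H_t$, whose values are dense in each $H_t$, and such that $t\mapsto\|f_t\|_t$ is continuous. We write $f$ for $f_t$. The example to keep in mind is $H_t=L^2(\mu_t)$, with $\D$ a set of continuous functions on $E$.

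\begin{definition}
A \emph{transition family} is a collection $T$ of linear contractions $T_{s,t}\colon H_t\to H_s$, $0\le s\le t\le1$, such that $T_{t,t}$ is the identity and the \emph{coefficients}
\[
(s,t)\mapsto\langle f,T_{s,t}\f\rangle_s,\qquad f,\f\in\D,
\]
are continuous. We give the set of transition families the topology of uniform convergence of each coefficient. This topology is metrizable.
\end{definition}

For transition families $S,T$ and $c\in[0,1]$, set
\[
(S\otimes_cT)_{s,t}=\begin{cases}S_{s,t}&\text{if }t\le c,\\ S_{s,c}T_{c,t}&\text{if }s\le c\le t,\\ T_{s,t}&\text{if }c\le s.\end{cases}
\]
A set $\K$ of transition families is \emph{stable} if $S\otimes_cT\in\K$ for all $S,T\in\K$ and all $c$. We say that $T$ \emph{splits} at $c$ if $T\otimes_cT=T$. The goal of this section is the following theorem.

\begin{theorem}\label{thm:prop}
Every nonempty compact stable set of transition families contains an element $T$ such that
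\[
T_{s,u}=T_{s,t}T_{t,u}\qquad\text{for all }0\le s\le t\le u\le1 .
\]
\end{theorem}

In the next three lemmas, $\K$ is nonempty, compact and stable.

\begin{lemma}\label{lem:basic}
Let $b,c\in[0,1]$, $\f\in H_b$ and $f\in\D$.
\begin{enumerate}
\item[(i)] The map $(T,s)\mapsto\langle f,T_{s,b}\f\rangle_s$ is continuous on $\K\times[0,b]$. The map $(T,t)\mapsto\langle\f,T_{b,t}f\rangle_b$ is continuous on $\K\times[b,1]$.
\item[(ii)] The map $(T,s)\mapsto\|T_{s,b}\f\|_s$ is lower semicontinuous on $\K\times[0,b]$.
\item[(iii)] The map $\otimes_c\colon\K\times\K\to\K$ is continuous in each variable separately.
\item[(iv)] The family $S\otimes_cT$ splits at $c$. It also splits at $b$ if both $S$ and $T$ do.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (i) holds by definition if $\f$ is the value of a section in $\D$. The general case follows by uniform approximation, since the operators are contractions and $\sup_t\|f\|_t<\infty$. Statement (ii) follows from (i) and the formula
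\[
\|T_{s,b}\f\|_s^2=\sup_{f\in\D}\big(2\langle f,T_{s,b}\f\rangle_s-\|f\|_s^2\big).
\]

For (iii), let $S^n\to S$. Then $S^n_{s,t}\to S_{s,t}$ in the weak operator topology for all $s\le t$. Composition with a fixed operator is continuous for that topology. Hence $S\otimes_cT$ is the only limit point of $S^n\otimes_cT$ in the compact set $\K$. The second variable is treated in the same way.

For (iv), let $R=S\otimes_cT$. It splits at $c$ by definition. Suppose $b\le c$ and $s\le b\le t$. If $t\le c$, then $R_{s,t}=R_{s,b}R_{b,t}$ because $S$ splits at $b$. If $t>c$, then $R_{s,t}=S_{s,b}S_{b,c}T_{c,t}=R_{s,b}R_{b,t}$. The case $b\ge c$ is symmetric.
\end{proof}

\subsection{Almost monotone families}

If $T$ splits at every time, then $t\mapsto\|T_{t,b}\f\|_t$ is nondecreasing. We first achieve this approximately, for finitely many vectors.

A \emph{list} is a finite set $\Lambda$ of pairs $(b,\f)$ with $b\in[0,1]$ and $\f\in H_b$. We call these $b$ the \emph{times} of $\Lambda$. For $\e>0$, let $\K(\Lambda,\e)$ be the set of $T\in\K$ that split at all times of $\Lambda$ and satisfy
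\begin{equation}\label{eq:almost}
\|T_{s,b}\f\|_s\le\|T_{t,b}\f\|_t+\e\qquad\text{for all }(b,\f)\in\Lambda\text{ and all }0\le s\le t\le b .
\end{equation}

\begin{lemma}\label{lem:nonempty}
Each set $\K(\Lambda,\e)$ is nonempty.
\end{lemma}

\begin{proof}
Fix $S\in\K$. We construct times $1=t_0>t_1>\cdots$ and finite sets $\Phi_k\subset H_{t_k}$, starting with $\Phi_0=\{\f:(1,\f)\in\Lambda\}$. If $t_k>0$, let $t_{k+1}$ be the largest $t\in[0,t_k)$ such that $t=0$, or $t$ is a time of $\Lambda$, or
\begin{equation}\label{eq:drop}
\|S_{t,t_k}\psi\|_t\le\|\psi\|_{t_k}-\e\quad\text{for some }\psi\in\Phi_k .
\end{equation}
A largest such $t$ exists: by Lemma \ref{lem:basic}(ii), condition \eqref{eq:drop} defines a closed subset of $[0,t_k]$, and this subset does not contain $t_k$. Put
\[
\Phi_{k+1}=S_{t_{k+1},t_k}\Phi_k\ \cup\ \{\f:(t_{k+1},\f)\in\Lambda\}.
\]
The successive images of a vector $\f$ of the list have nonincreasing norms. They can therefore cause a stop through \eqref{eq:drop} at most $\|\f\|/\e$ times. Hence $t_N=0$ for some finite $N$, and every time of $\Lambda$ is one of the $t_k$.

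Starting from $S$, apply the operations $R\mapsto R\otimes_{t_k}R$ for $k=0,\dots,N$. The result $T\in\K$ splits at every $t_k$, by Lemma \ref{lem:basic}(iv), and it agrees with $S$ within each interval $[t_{k+1},t_k]$. Let $(b,\f)\in\Lambda$ and $s<t\le b$. Choose $k$ with $t_{k+1}<t\le t_k$. Then $t_k\le b$, and $\psi=T_{t_k,b}\f$ belongs to $\Phi_k$. Since \eqref{eq:drop} fails at $t$,
\[
\|T_{s,b}\f\|_s=\|T_{s,t_k}\psi\|_s\le\|\psi\|_{t_k}<\|S_{t,t_k}\psi\|_t+\e=\|T_{t,b}\f\|_t+\e. \qedhere
\]
\end{proof}

The sets $\K(\Lambda,\e)$ need not be closed, so compactness does not give a point in all of them. It gives the following instead.

\begin{lemma}\label{lem:star}
The set $\K^*=\bigcap_{\Lambda,\e}\overline{\K(\Lambda,\e)}$ is nonempty, compact and stable.
\end{lemma}

\begin{proof}
The set $\K(\Lambda,\e)$ shrinks as $\Lambda$ grows and as $\e$ decreases. So $\K^*$ is compact and, by Lemma \ref{lem:nonempty}, nonempty.

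Let $S,T\in\K^*$ and $c\in[0,1]$. Fix $\Lambda$, $\e$ and an open neighbourhood $U$ of $S\otimes_cT$ in $\K$. We approximate the right factor first. By Lemma \ref{lem:basic}(iii) there is $T'\in\K(\Lambda,\e/2)$ with $S\otimes_cT'\in U$. Enlarge the list to
\[
\Lambda'=\Lambda\cup\{(c,T'_{c,b}\f):(b,\f)\in\Lambda,\ b>c\}.
\]
By Lemma \ref{lem:basic}(iii) again, there is $S'\in\K(\Lambda',\e/2)$ with $R:=S'\otimes_cT'\in U$.

We check that $R\in\K(\Lambda,\e)$. It splits at the times of $\Lambda$ by Lemma \ref{lem:basic}(iv). Let $(b,\f)\in\Lambda$. If $b\le c$, then $R_{t,b}\f=S'_{t,b}\f$ and \eqref{eq:almost} holds. If $b>c$, then
\[
R_{t,b}\f=T'_{t,b}\f\quad\text{for }t\in[c,b],\qquad R_{t,b}\f=S'_{t,c}(T'_{c,b}\f)\quad\text{for }t\in[0,c].
\]
So \eqref{eq:almost} holds with $\e/2$ on each of the two intervals, and hence with $\e$ on $[0,b]$. Thus $U$ meets $\K(\Lambda,\e)$. As $U$, $\Lambda$ and $\e$ were arbitrary, $S\otimes_cT\in\K^*$.
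\end{proof}

\subsection{Proof of Theorem \ref{thm:prop}}

The intersection of a chain of nonempty compact stable sets is nonempty, compact and stable. By Zorn's lemma, the given set contains a minimal set $\K$ with these three properties. Lemma \ref{lem:star} then gives $\K^*=\K$, that is,
\begin{equation}\label{eq:dense}
\K(\Lambda,\e)\text{ is dense in }\K\text{ for every }\Lambda\text{ and every }\e>0 .
\end{equation}
We apply Baire's theorem in the compact metrizable space $\K$. Recall that an $F_\sigma$ set disjoint from a dense set is meagre.

\medskip
\emph{Step 1 -- A generic $T\in\K$ splits at every rational time.}
Fix rational $s\le q\le t$, sections $f,\f\in\D$, and an orthonormal basis $(e_j)$ of $H_q$. The function
\[
\Delta(T)=\langle f,(T_{s,t}-T_{s,q}T_{q,t})\f\rangle_s=\langle f,T_{s,t}\f\rangle_s-\sum_j\langle f,T_{s,q}e_j\rangle_s\langle e_j,T_{q,t}\f\rangle_q
\]
is the pointwise limit of the continuous functions $\Delta_n$ obtained by truncating the sum. Hence
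\[
\{\Delta\ne0\}=\bigcup_{i,N}\bigcap_{n\ge N}\{|\Delta_n|\ge1/i\}
\]
is an $F_\sigma$ set. It is disjoint from $\K(\{(q,0)\},1)$, so it is meagre by \eqref{eq:dense}. Let $T$ lie outside these countably many meagre sets. For each rational $q$, the identity $\Delta(T)=0$ extends to all real $s\le q$, and then to all real $t\ge q$, by Lemma \ref{lem:basic}(i). Thus $T$ splits at $q$.

\medskip
\emph{Step 2 -- A generic $T\in\K$ has monotone norms.}
Fix $\f\in\D$, rational times $q\le b$, and rational numbers $\alpha<\beta$. Consider the set
\[
\Big\{T\in\K:\ \min_{t\in[q,b]}\|T_{t,b}\f\|_t\le\alpha\Big\}\cap\Big\{T\in\K:\ \|T_{q,b}\f\|_q>\beta\Big\}.
\]
By Lemma \ref{lem:basic}(ii) and the compactness of $[q,b]$, the first set is closed and the second is open. The intersection is therefore an $F_\sigma$ set. It is disjoint from $\K(\{(b,\f)\},\beta-\alpha)$, so it is meagre. Outside these countably many meagre sets we have
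\begin{equation}\label{eq:mono}
\|T_{q,b}\f\|_q\le\|T_{t,b}\f\|_t\qquad\text{for all }\f\in\D,\text{ all rational }q\le b,\text{ and all real }t\in[q,b].
\end{equation}

\medskip
\emph{Step 3 -- Splitting at every time.}
By Baire's theorem, some $T\in\K$ satisfies the conclusions of both steps. Let $s<t<b$ with $b$ rational, let $\f\in\D$, and put $\psi=T_{t,b}\f$. For rational $q\in(s,t)$ define two vectors of $H_q$:
\[
x_q=T_{q,b}\f,\qquad y_q=T_{q,t}\psi .
\]
Both have norm at most $\|\psi\|_t$. For $x_q$ this is \eqref{eq:mono}, and for $y_q$ it is contractivity. By Lemma \ref{lem:basic}(i), both $\langle f,x_q\rangle_q$ and $\langle f,y_q\rangle_q$ tend to $\langle f,\psi\rangle_t$ as $q\uparrow t$, for every $f\in\D$. Expanding the squares, we find
\[
\limsup_{q\uparrow t}\|x_q-f\|_q\le\|\psi-f\|_t,\qquad \limsup_{q\uparrow t}\|y_q-f\|_q\le\|\psi-f\|_t .
\]
Since $\D$ is dense in $H_t$, it follows that $\|x_q-y_q\|_q\to0$. As $T$ splits at $q$,
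\[
\|T_{s,b}\f-T_{s,t}T_{t,b}\f\|_s=\|T_{s,q}(x_q-y_q)\|_s\le\|x_q-y_q\|_q\longrightarrow0 .
\]
Thus $\langle f,T_{s,b}\f\rangle_s=\langle T_{s,t}^*f,T_{t,b}\f\rangle_t$ for all $f,\f\in\D$ and all rational $b>t$. Both sides are continuous in $b\in[t,1]$. Hence $T_{s,u}=T_{s,t}T_{t,u}$ whenever $s<t<u$. The cases $s=t$ and $t=u$ are trivial. \qed

\section{The Markov decomposition theorem}\label{sec:main}

\subsection{Selection of a Markov law}

We return to the setting of Section \ref{sec:laws}. Let $\D$ be a countable set of bounded Borel functions on $E$ that, for every $t$, is contained in $L^1(\mu_t)$ and dense in $H_t=L^2(\mu_t)$.

\begin{theorem}\label{thm:selection}
Let $\Pp$ be a nonempty set of laws, equipped with a compact topology. Assume:
\begin{enumerate}
\item[(H1)] For $n\ge1$ and $f_0,\dots,f_n\in\D$, the map $(\eta,t_0,\dots,t_n)\mapsto\int\prod_if_i(X_{t_i})\,d\eta$ is continuous on $\Pp\times[0,1]^{n+1}$.
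\item[(H2)] Any two elements of $\Pp$ have, at any time, a concatenation in $\Pp$.
\end{enumerate}
Then $\Pp$ contains a Markov law.
\end{theorem}

\begin{proof}
By (H1), the norms $\|f\|_t$, $f\in\D$, are continuous in $t$, the operators \eqref{eq:Teta} form a transition family $T^\eta$, and the map $\eta\mapsto T^\eta$ is continuous. If $\zeta$ is a concatenation of $\eta,\eta'$ at $c$, then $T^\zeta=T^\eta\otimes_cT^{\eta'}$ by Definition \ref{def:concat}. So $\{T^\eta:\eta\in\Pp\}$ is compact and stable. Theorem \ref{thm:prop} gives $\eta\in\Pp$ such that $T:=T^\eta$ splits at every time.

We look for $\zeta\in\Pp$ such that
\begin{equation}\label{eq:product}
\int\prod_{i=0}^nf_i(X_{t_i})\,d\zeta=\Big\langle f_0,\ T_{t_0,t_1}\big(f_1\,T_{t_1,t_2}(\cdots f_{n-1}\,T_{t_{n-1},t_n}f_n)\big)\Big\rangle_{t_0}
\end{equation}
for all $n\ge1$, $t_0<\dots<t_n$ and $f_i\in L^1\cap L^\infty(\mu_{t_i})$. For a finite set $\pi\subset[0,1]$, let $\Pp_\pi$ be the set of $\zeta\in\Pp$ satisfying \eqref{eq:product} whenever all $t_i$ lie in $\pi$. Both sides of \eqref{eq:product} are $L^2$-continuous in each $f_i$ when the others are fixed. It therefore suffices to test with $f_i\in\D$. The right side does not depend on $\zeta$, so $\Pp_\pi$ is closed by (H1).

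We show that $\Pp_\pi$ is nonempty, by induction on the number of points of $\pi$. If there are at most two points, then $\eta\in\Pp_\pi$. Let $\zeta\in\Pp_\pi$, $c=\max\pi$ and $u>c$. Let $\zeta'\in\Pp$ be a concatenation of $\zeta,\eta$ at $c$. Then $\zeta'\in\Pp_\pi$, and for every cylinder function $A$ on $\pi$,
\[
\int A\,f(X_u)\,d\zeta'=\int A\cdot(T_{c,u}f)(X_c)\,d\zeta .
\]
Apply \eqref{eq:product} to the right side. If the last time $t$ in $A$ is smaller than $c$, use also $T_{t,c}T_{c,u}=T_{t,u}$. This shows that $\zeta'\in\Pp_{\pi\cup\{u\}}$. By compactness, some $\zeta$ belongs to all the sets $\Pp_\pi$.

Finally, fix $t$ and cylinder functions $A$ on $[0,t)$ and $B$ on $(t,1]$. Taking adjoints in \eqref{eq:product} gives
\[
\int A\,f(X_t)\,B\,d\zeta=\int_E\alpha f\beta\,d\mu_t,
\]
where $\alpha$ depends only on $A$ and $\beta$ only on $B$. The same formula with $B$ or $A$ omitted shows that $\alpha=\zeta[A\,|\,X_t]$ and $\beta=\zeta[B\,|\,X_t]$. This is \eqref{eq:markov} for such $A$ and $B$. Functions of $X_t$ factor out of the conditional expectations, and the measures $\mu_s$ are $\sigma$-finite. A monotone class argument therefore gives \eqref{eq:markov} in general.
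\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
Let $(x_j)$ be dense in $E$. Let $\D$ be the algebra over $\mathbb Q$ generated by $1$ and the functions $\min\{1,\operatorname{dist}(\cdot,x_j)\}$. It consists of bounded Lipschitz functions and is dense in $L^2(\mu)$ for every probability measure $\mu$. Condition (H1) holds because $(\omega,t_0,\dots,t_n)\mapsto\prod_if_i(\omega_{t_i})$ is bounded and continuous. Condition (H2) is assumed.
\end{proof}

\subsection{Removing the weights}

The representations of $\rho$ do not have common marginals on $\cone_\Om$. They acquire them after averaging over all rescalings of the curves. This device is familiar from the spectral representation of max-stable processes \cite{dH}. Take
\[
E=\cone_\Om\setminus\{0\}\cong\Om\times(0,\infty),\qquad\mathfrak o=0,\qquad W=\car_\Om\setminus\{0\},\qquad\mu_t=\rho_t\otimes k^{-2}dk .
\]
For $\sigma\in\M^+(\car_\Om)$, define a measure $\hat\sigma$ on $W$ by
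\[
\int_W\Psi\,d\hat\sigma=\int_W\int_0^\infty\Psi(\lambda\omega)\,\frac{d\lambda}{\lambda^2}\,d\sigma(\omega),\qquad\Psi\ge0 .
\]

\begin{lemma}\label{lem:lift}
Let $\sigma\in\M^+(\car_\Om)$.
\begin{enumerate}
\item[(i)] The measure $\sigma$ satisfies \eqref{eq:rep} if and only if $\hat\sigma$ is a law with marginals $\mu_t$.
\item[(ii)] In that case, $\hat\sigma[A\,|\,X_t](x,k)=\int A(k\omega)\,d\sigma_{t,x}(\omega)$ for bounded $A$. If moreover $\hat\sigma$ is Markov, then $\sigma$ is a Markov representation.
\item[(iii)] The measure $\hat\sigma$ does not change if $\sigma$ is replaced by its \emph{normalization}, the image of $\|h\|_{L^1}\sigma$ under $\omega\mapsto\omega/\|h\|_{L^1}$. The normalization is determined by $\hat\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The substitution $k=\lambda h(t)$ gives
\begin{equation}\label{eq:polar}
\int_{\{h(t)>0\}}\Psi\,d\hat\sigma=\int\!\!\int_0^\infty\Psi(k\omega)\,\frac{dk}{k^2}\,d\sigma_t(\omega).
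\end{equation}
Since $h(t)=1$ holds $\sigma_t$-a.e., this proves (i) and the formula in (ii).

Suppose that $\hat\sigma$ is Markov. The $\sigma$-algebras $\mathcal F_{[0,t]}$ and $\mathcal F_{[t,1]}$ are countably generated, because the paths are continuous. Hence, for $\mu_t$-a.e.\ $(x,k)$, the past and the future of $k\omega$ are independent under $\sigma_{t,x}$. The constant factor $k$ does not affect independence, which proves (ii).

For (iii), substitute $k=\lambda\|h\|_{L^1}$. This also shows that the normalization is the image under $\omega\mapsto\omega/\|h\|_{L^1}$ of the restriction of $\hat\sigma$ to $\{\|h\|_{L^1}\ge1\}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\mathcal R$ be the set of all measures $\sigma$ as in Theorem \ref{thm:BCF}(iii), with the narrow topology. It is nonempty. By Lemma \ref{lem:lift}(iii) we may identify it with $\Pp=\{\hat\sigma:\sigma\in\mathcal R\}$. We verify the hypotheses of Theorem \ref{thm:selection}.

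\medskip
\emph{Step 1 -- $\mathcal R$ is compact.}
By \eqref{eq:rep} and \eqref{eq:ODE}, every $\sigma\in\mathcal R$ satisfies
\[
\sigma(\car_\Om)=\int_0^1\rho_t(\Om)\,dt,\qquad\int\mathscr F\,d\sigma=\int_0^1\!\int_\Om 1+|v|^2+|g|^2\,d\rho_t\,dt .
\]
So $\mathcal R$ is bounded and, by Theorem \ref{thm:BCF}(ii), tight. If $\|h\|_{L^1}=1$, then
\[
\|h\|_\infty\le1+\|\dot h\|_{L^1}\le1+\mathscr F(\omega)^{1/2}.
\]
Hence $\|h\|_\infty$ is uniformly integrable with respect to $\mathcal R$.

Let $\sigma^n\in\mathcal R$ converge to $\sigma$. Then $\sigma$ is concentrated on the closed set $\{\|h\|_{L^1}=1\}$. It is concentrated on $\Ha_\Om$ by lower semicontinuity of $\mathscr F$, and it satisfies \eqref{eq:rep} by uniform integrability. To recover \eqref{eq:ODE} we use the approximation argument of \cite{AGS,BCF}. For $\phi\in C^1(\Om)$ and $s<t$, put
\[
\Psi_{\bar v,\bar g}(\omega)=h(t)\phi(\gamma(t))-h(s)\phi(\gamma(s))-\int_s^th(r)\,(\bar v\cdot\nabla\phi+\bar g\phi)(r,\gamma(r))\,dr .
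\]
By Theorem \ref{thm:BCF}(i), $\Psi_{v,g}=0$ holds $\sigma^n$-a.e. Given $\delta>0$, choose bounded continuous $\bar v,\bar g$ with $\int_0^1\!\int|v-\bar v|+|g-\bar g|\,d\rho_r\,dr\le\delta$. Then $\Psi_{\bar v,\bar g}$ is continuous on $\car_\Om$. Moreover, $|\Psi_{v,g}-\Psi_{\bar v,\bar g}|$ has integral at most $\|\phi\|_{C^1}\delta$ with respect to every measure satisfying \eqref{eq:rep}. Therefore
\[
\int|\Psi_{v,g}|\,d\sigma\le\|\phi\|_{C^1}\delta+\liminf_{n\to\infty}\int|\Psi_{\bar v,\bar g}|\,d\sigma^n\le2\|\phi\|_{C^1}\delta .
\]
So $\Psi_{v,g}=0$ holds $\sigma$-a.e. Take $s,t$ rational and $\phi\in\{1,x_1,\dots,x_d\}$. We obtain $\dot h=gh$ and $(h\gamma)'=h(v+g\gamma)$ along $\sigma$-a.e.\ curve. By Theorem \ref{thm:BCF}(i) this gives \eqref{eq:ODE}, so $\sigma\in\mathcal R$.

\medskip
\emph{Step 2 -- Condition (H1).}
Choose a countable set $\D\subset C_c(E)$ such that every element of $C_c(E)$ is a uniform limit of elements of $\D$ supported in a common compact set. For $f_0,\dots,f_n\in\D$, the integral in (H1) is the $\sigma$-integral of
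\[
\int_0^\infty\prod_if_i(\lambda\omega_{t_i})\,\frac{d\lambda}{\lambda^2}.
\]
There is $\kappa>0$ such that the integrand vanishes when $\lambda\|h\|_\infty<\kappa$. So this expression is bounded by $C\|h\|_\infty$, and it is jointly continuous in $(\omega,t_0,\dots,t_n)$ by dominated convergence. Now (H1) follows from the uniform integrability in Step 1.

\medskip
\emph{Step 3 -- Condition (H2).}
Let $\sigma,\sigma'\in\mathcal R$ and $c\in[0,1]$. We glue the curves that carry mass at time $c$ and cut the others.

Let $\zeta_x$ be the distribution of the curve that follows a sample of $\sigma_{c,x}$ on $[0,c]$ and an independent sample of $\sigma'_{c,x}$ on $[c,1]$. Both samples equal $\delta_x$ at time $c$. Put $\zeta^0=\int\zeta_x\,d\rho_c(x)$. Let $\zeta^-$ be the image of $\sigma|_{\{h(c)=0\}}$ under $\omega\mapsto\one_{[0,c]}\omega$. Let $\zeta^+$ be the image of $\sigma'|_{\{h(c)=0\}}$ under $\omega\mapsto\one_{[c,1]}\omega$. The system \eqref{eq:ODE} is local in time and linear in $h$. So the finite measure $\zeta=\zeta^0+\zeta^-+\zeta^+$ is concentrated on $\Ha_\Om^{v,g}$.

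Let $A$ and $B$ be cylinder functions on $[0,c]$ and $[c,1]$. By \eqref{eq:polar} and the construction,
\[
\int A\,d\hat\zeta^0=\int_{\{h(c)>0\}}A\,d\hat\sigma,\qquad\int A\,d\hat\zeta^-=\int_{\{h(c)=0\}}A\,d\hat\sigma,\qquad\int A\,d\hat\zeta^+=0 .
\]
Hence $\int A\,d\hat\zeta=\int A\,d\hat\sigma$, and likewise $\int B\,d\hat\zeta=\int B\,d\hat\sigma'$. In particular, $\hat\zeta$ has marginals $\mu_t$. The product $AB$ vanishes $\hat\zeta^\pm$-a.e. So independence under $\zeta_x$ and Lemma \ref{lem:lift}(ii) give
\[
\int AB\,d\hat\zeta=\int AB\,d\hat\zeta^0=\int_E\hat\sigma[A\,|\,X_c]\;\hat\sigma'[B\,|\,X_c]\,d\mu_c .
\]
Thus $\hat\zeta$ is a concatenation of $\hat\sigma,\hat\sigma'$. By Lemma \ref{lem:lift}(i), $\zeta$ satisfies \eqref{eq:rep}. Its normalization is therefore finite and belongs to $\mathcal R$, and $\hat\zeta\in\Pp$ by Lemma \ref{lem:lift}(iii).

\medskip
\emph{Step 4 -- Conclusion.}
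Theorem \ref{thm:selection} and Lemma \ref{lem:lift}(ii) give a Markov representation $\sigma\in\mathcal R$. It remains to make $\{h>0\}$ connected. For each component $J$ of $\{h>0\}$, put $\omega_J=\one_J\omega$ and $m_J=\int_Jh\,dt$. Since $h$ vanishes on the relative boundary of $J$ in $[0,1]$, we have $\omega_J\in\Ha^{v,g}_\Om$. Define
\[
\bar\sigma=\int\sum_Jm_J\,\delta_{\omega_J/m_J}\,d\sigma(\omega).
\]
The sum is measurable in $\omega$: label each component by the first rational that it contains, in a fixed enumeration. The measure $\bar\sigma_t$ is the image of $\sigma_t$ under the map that keeps only the component containing $t$. This map fixes $\gamma(t)$ and acts separately on $\omega|_{[0,t]}$ and on $\omega|_{[t,1]}$. So $\bar\sigma$ is again a Markov representation of $\rho$, and it has all the stated properties. \qed

\begin{remark}
For $\sigma$ as in Theorem \ref{thm:main}, define weighted kernels by
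\[
K_{s,t}\phi(x)=\int h(t)\phi(\gamma(t))\,d\sigma_{s,x}.
\]
They satisfy $K_{s,u}=K_{s,t}K_{t,u}$ $\rho_s$-a.e., for all $s\le t\le u$. Indeed, a curve with $h(s)h(u)>0$ has $h(t)>0$. So for $f,\phi\ge0$, the Markov property at $t$ gives
\[
\int fK_{s,u}\phi\,d\rho_s=\int_{\{h(s)>0\}}f(\gamma(s))\,h(u)\phi(\gamma(u))\,d\sigma_t=\int fK_{s,t}K_{t,u}\phi\,d\rho_s .
\]
\end{remark}

\section{Fokker--Planck equations and optimal lifts}\label{sec:FP}

Both results of this section follow from Theorem \ref{thm:cont}.

\subsection{Proof of Theorem \ref{thm:FP}}

Let $\Pp$ be the set of solutions of the martingale problem with marginals $\mu_t$. Trevisan's superposition principle \cite[Theorem 2.5]{Tr} states that $\Pp$ is nonempty under our hypotheses. It is stable under concatenation by Lemma \ref{lem:mart}. It remains to prove compactness.

We first show that $\Pp$ is closed. The martingale property means that
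\[
\int A\,\Big(\phi(X_t)-\phi(X_s)-\int_s^tL_r\phi(X_r)\,dr\Big)\,d\eta=0
\]
for all $s\le t$ and all bounded continuous $\mathcal F_{[0,s]}$-measurable $A$. Approximate $L\phi$ in $L^1(dr\otimes\mu_r)$ by bounded continuous functions. On the closed set of laws with marginals $\mu_r$, the left side is then a uniform limit of narrowly continuous functions of $\eta$. So $\Pp$ is closed.

We now show that $\Pp$ is tight. Under $\eta\in\Pp$, localization shows that $X$ is a continuous semimartingale with drift $\int v_r(X_r)\,dr$ and quadratic covariation $\int a_r(X_r)\,dr$. Let $G_n=\{(r,x):|v|+|a|>n\}$, and write
\[
X=X_0+Y^n+Z^n,\qquad Z^n_t=\int_0^t\one_{G_n}(r,X_r)\,dX_r .
\]
The process $Y^n$ has bounded coefficients. So $\mathbb E|Y^n_t-Y^n_s|^4\le C_n|t-s|^2$ by the Burkholder--Davis--Gundy inequality. By Doob's inequality,
\[
\mathbb E\sup_t|Z^n_t|\le\iint_{G_n}|v|\,d\mu_r\,dr+2\Big(\iint_{G_n}\operatorname{tr}a\,d\mu_r\,dr\Big)^{1/2},
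\]
which tends to $0$ as $n\to\infty$. Neither bound depends on $\eta$. By Kolmogorov's criterion for $Y^n$, the modulus of continuity of $X$ tends to zero in probability, uniformly over $\Pp$. Since $X_0$ has the fixed law $\mu_0$, the set $\Pp$ is tight. \qed

\subsection{Proof of Theorem \ref{thm:lisini}}

For an interval $I$, let $\mathcal A_I(\omega)=\int_I|\dot\omega_t|^p\,dt$, with value $\infty$ if $\omega$ is not absolutely continuous on $I$. This functional is lower semicontinuous on $C([0,1];E)$. Lisini \cite{Li} proved that every law $\eta$ with marginals $\mu_t$ satisfies
\[
\int\mathcal A_I\,d\eta\ge\int_I|\dot\mu_t|^p\,dt,
\]
and that some law attains equality for $I=[0,1]$. Let $\Pp$ be the set of all laws that attain it. Then $\Pp$ is nonempty and closed. Its elements attain equality on both $[0,c]$ and $[c,1]$, so $\Pp$ is stable under concatenation.

For tightness, let $(q_j)_{j\ge1}$ enumerate the rationals in $[0,1]$. Given $\e>0$, choose compact sets $K_j\subset E$ with $\mu_{q_j}(E\setminus K_j)\le2^{-j}\e$. The set
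\[
\{\omega:\ \mathcal A_{[0,1]}(\omega)\le1/\e,\ \ \omega_{q_j}\in K_j\text{ for all }j\}
\]
is compact, by equicontinuity and the completeness of $E$. Its complement has measure at most $\e\,(1+\int_0^1|\dot\mu_t|^p\,dt)$ under every $\eta\in\Pp$. \qed

\section{Kellerer's theorem in every dimension}\label{sec:kellerer}

Martingales with given marginals may be forced to jump, so we work with finite-dimensional distributions. The required continuity in time comes from strict convexity. Let $(\mu_t)$ be as in Theorem \ref{thm:kellerer}, and set
\[
\psi(x)=\sqrt{1+|x|^2},\qquad\theta(t)=\int\psi\,d\mu_t .
\]
The function $\theta$ is nondecreasing.

\begin{lemma}\label{lem:modulus}
There is a nondecreasing function $\varpi$, depending only on $\mu_1$, with $\varpi(0)=\varpi(0+)=0$ and the following property. If $(Y,Z)$ is a martingale and the law of $Z$ is $\preceq\mu_1$, then
\[
\mathbb E|Z-Y|\le\varpi\big(\mathbb E\psi(Z)-\mathbb E\psi(Y)\big).
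\]
\end{lemma}

\begin{proof}
Let $D(y,z)=\psi(z)-\psi(y)-\nabla\psi(y)\cdot(z-y)\ge0$. Since $\nabla\psi$ is bounded, $\mathbb ED(Y,Z)=\mathbb E\psi(Z)-\mathbb E\psi(Y)$. For each $R>0$ there is $c_R>0$ with $D(y,z)\ge c_R|z-y|^2$ whenever $|y|,|z|\le2R$. If instead $\max\{|y|,|z|\}>2R$, then $|z-y|\le4(|y|-R)_++4(|z|-R)_+$. The function $(|x|-R)_+$ is convex, so
\[
\mathbb E|Z-Y|\le\big(c_R^{-1}\,\mathbb ED(Y,Z)\big)^{1/2}+8\int(|x|-R)_+\,d\mu_1 .
\]
Take the infimum over $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kellerer}]
\emph{Step 1 -- Reduction to continuous $\theta$.}
Strassen's theorem and Lemma \ref{lem:modulus} give $W_1(\mu_s,\mu_t)\le\varpi(|\theta(t)-\theta(s)|)$. If $\theta$ is constant, then so is $\mu_t$, and a constant process solves the problem.

Otherwise, $\nu_{\theta(t)}:=\mu_t$ defines a uniformly $W_1$-continuous map on $\theta([0,1])$. Extend it by continuity to the closure of this set, and then affinely across the complementary intervals. The convex order is preserved by $W_1$-limits. We therefore obtain a family $(\nu_r)$, $r\in[\theta(0),\theta(1)]$, that increases in convex order and satisfies $\int\psi\,d\nu_r=r$. If $(Y_r)$ is a Markov martingale with marginals $\nu_r$, then $X_t=Y_{\theta(t)}$ is a Markov martingale with marginals $\mu_t$. After an affine change of time, we may thus assume that $\theta$ is continuous.

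\medskip
\emph{Step 2 -- The set of martingale laws.}
This step recovers the existence result of \cite{HR}. Let $W=(\R^d)^{[0,1]}$. Give the set of laws with marginals $\mu_t$ the topology of narrow convergence of finite-dimensional distributions. By Kolmogorov's extension theorem, this space is a projective limit of compact sets of couplings. Hence it is compact.

For a finite set $\pi\subset[0,1]$, consider the laws under which $(X_t)_{t\in\pi}$ is a martingale. They form a closed set, because the marginals are fixed and have finite first moments. This set is nonempty: glue Strassen's couplings between consecutive points of $\pi$, and take the other coordinates independent. These sets decrease as $\pi$ grows. So their intersection $\Pp$, the set of martingale laws with marginals $\mu_t$, is nonempty and compact.

\medskip
\emph{Step 3 -- Selection.}
Take $\D$ as in the proof of Theorem \ref{thm:cont}, so that its elements are bounded and Lipschitz. For fixed times, the integral in (H1) is continuous in $\eta$. By Lemma \ref{lem:modulus},
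\[
\int|X_t-X_s|\,d\eta\le\varpi(|\theta(t)-\theta(s)|)\qquad\text{for all }\eta\in\Pp .
\]
So the integral in (H1) is also continuous in the times, uniformly in $\eta$. This proves (H1). Condition (H2) is Lemma \ref{lem:mart} with $M=X$. By Theorem \ref{thm:selection}, $\Pp$ contains a Markov law.
\end{proof}

The theorem extends to $t\in[0,\infty)$, by concatenating the processes obtained on the intervals $[n,n+1]$.

\begin{remark}\label{rem:sharp}
Write $\mathcal F_t=\mathcal F_{[0,t]}$ and $\mathcal F_{t+}=\bigcap_{u>t}\mathcal F_u$. For each probability law $\eta$ constructed in Theorems \ref{thm:cont}--\ref{thm:kellerer}, the space $L^2(\eta)$ is separable. Its subspaces $L^2(\mathcal F_{t+})\ominus L^2(\mathcal F_t)$ are pairwise orthogonal, so only countably many are nontrivial. Hence the Markov property also holds with respect to $\mathcal F_{t+}$ at all but countably many times.

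Exceptional times cannot be excluded, even for the continuity equation on the line. Take
\[
v(x)=2\operatorname{sgn}(x)\sqrt{|x|},\qquad \mu_t=\tfrac12(\delta_{t^2}+\delta_{-t^2}).
\]
The only continuous process with these marginals is $X_t=\xi t^2$, where $\xi$ is a uniform random sign. It is Markov. But $\xi$ is $\mathcal F_{0+}$-measurable while $X_0=0$, so it is not Markov for the right-continuous filtration.
\end{remark}

\end{document}
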